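# Finiteness of the non-abelian reciprocity locus of a curve over any number field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kim's non-abelian reciprocity law places the rational points of a curve $X/F$ in a set $X(F_v)_\infty$ of $v$-adic points. We prove that this set is finite for every projective curve of genus at least two, every number field $F$ and every odd place $v$. More generally, for any hyperbolic curve and any place $v\mid p$, descent along $p$-group covers cuts out a finite set of $v$-adic points. This also removes the hypothesis on CM subfields from a theorem of Betts and Stix.

## 1. Introduction

Let $X$ be a smooth projective curve of genus at least $2$ over a number field $F$, with a rational base point. Kim [K] defines subsets $X(\mathbb A_F)_1\supset X(\mathbb A_F)_2\supset\cdots$ as iterated kernels of reciprocity maps. Let $X(F_v)_n$ be the projection of $X(\mathbb A_F)_n$ to $X(F_v)$. His main theorem gives
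$$X(F)\subset X(F_v)_\infty:=\bigcap_n X(F_v)_n .$$
He conjectures equality for odd places of good reduction, but his theorem gives no upper bound for the right side.

### Previous results

* Pridham [P] removed the base point and the cohomological hypotheses from Kim's construction. Overkamp [O] identified Kim's obstruction with descent under nilpotent groups of odd order.
* Betts and Stix [BS], building on Lawrence and Venkatesh [LV], proved that the full finite descent set has finite image in $X(F_v)$ if $F$ contains no CM subfield. For general $F$ their proof needs $v$ to be "self-conjugate", which excludes, for example, the split places of an imaginary quadratic field. Their theorem imposes descent under all finite covers, so it does not bound Kim's set, even over $\mathbb Q$.
* Zehavi [Z] recently proved the Chabauty–Kim dimension inequality for all such curves over $\mathbb Q$ at odd primes $p$ of good reduction, extending [CK, EH]. In that case $X(\mathbb Q_p)_n$ is finite for large $n$. Over other number fields, the Chabauty–Kim method gives finiteness for special curves or under unproved conjectures; see [Do].

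### New results

Let $X/F$ be any smooth geometrically connected hyperbolic curve, projective or affine. Let $S$ be a finite set of finite places. Let $\mathcal X$ be a separated model of finite type over $\mathcal O_{F,S}$, proper if $X$ is proper. Fix any finite place $v$, above a prime $p$.

Let $\Delta$ be the maximal pro-$p$ quotient of $\pi_1(X_{\bar F})$, and let
$$1\to\Delta\to\Pi\to G_F\to1$$
be the corresponding quotient of $\pi_1(X)$. Fix decomposition groups $G_w\subset G_F$. A point $x\in X(F_w)$ gives a section $s_x:G_w\to\Pi$, up to $\Delta$-conjugacy.

**Definition.** Let $\mathcal N_v(\mathcal X)$ be the set of $x\in X(F_v)$ with the following property. For every open subgroup $\Delta'\subset\Delta$ that is normal in $\Pi$, there is a continuous homomorphic section $s$ of $\Pi/\Delta'\to G_F$ such that, modulo $\Delta'$ and up to $\Delta$-conjugacy,

* $s|_{G_v}=s_x$, and
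* for each finite $w\notin S$, $s|_{G_w}=s_{x_w}$ for some $x_w\in\mathcal X(\mathcal O_w)$.

**Theorem A.** *The set $\mathcal N_v(\mathcal X)$ is finite, for every number field $F$, every hyperbolic curve $X/F$, every $S$ and every finite place $v$.*

**Corollary 1.** *Let $X/F$ be projective of genus at least $2$, with a rational base point. Then Kim's set $X(F_v)_\infty$ is finite for every finite place $v\nmid2$, of good or bad reduction.*

**Corollary 2.** *Let $X/F$ be projective of genus at least $2$. Then the finite descent set $X(\mathbb A_F)^{\mathrm{f\text{-}cov}}_\bullet$ has finite image in $X(F_v)$ for every finite place $v$.*

The condition $v\nmid2$ appears only because Kim uses the prime-to-$2$ fundamental group.

Theorem A strengthens [BS] in two ways: it has no hypothesis on $F$ or $v$, and it uses only $p$-group covers. Unlike [Z], it covers all number fields, bad reduction and $p=2$. We do not prove Kim's conjectured equality. We also do not prove finiteness at a finite depth $n$, which [Z] gives in the cases it covers.

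Theorem A follows from a statement about local Galois representations.

**Theorem B.** *For $X,v,p$ as in Theorem A, there is a smooth projective morphism $\pi:\mathcal C\to X$ of relative dimension one such that $\mathbb V=R^1\pi_*\mathbb Z_p$ has the following properties.*

1. *The geometric fundamental group $\pi_1(X_{\bar F})$ acts on $\mathbb V$ through a pro-$p$ group.*
2. *The map sending $x\in X(F_v)$ to the isomorphism class of the semisimplification of the $G_v$-representation $\mathbb V_x\otimes\mathbb Q_p$ has finite fibres.*

### The idea

The use of $p$-adic period maps comes from [LV]. There and in [BS], non-semisimple representations are controlled by global purity, and this is the source of the hypothesis on $v$. Our argument for Theorem B(2) is local. The obstacle to a local argument is ordinary reduction, since the semisimplified Tate module is constant on a Serre–Tate disc.

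We avoid this obstacle with a version of Kodaira's family of cyclic covers [Ko]. We choose the branching so that the hermitian form on cohomology is *not split at $p$*. Every fibre then has a nonzero semisimple middle subquotient, and we show that this subquotient must vary. Isotropic subrepresentations are also used in [BS]. The use of many Galois-conjugate local systems of bounded rank follows Lawrence and Sawin [LS].

## 2. Results used

**(F) Faltings' lemma** ([Fa, proof of Satz 5]; [De, Théorème 3.1]). Given $F,S,p$ and $N$, there is a finite set $T$ of finite places outside $S$ with the following property. The character of a continuous representation $G_F\to \mathrm{GL}_N(\mathbb Q_p)$, unramified at the finite places outside $S$, is determined by its values at $\mathrm{Frob}_w$ for $w\in T$.

**(M) Big monodromy** (Landesman–Litt–Sawin [LLS, Theorem 1.3]). Let $Z\to\Sigma$ be a Galois cover of connected compact Riemann surfaces with group $G$, unramified outside a point $x$. Suppose that the irreducible representations of $G$ have dimension at most $m$, and that $\Sigma$ has genus greater than $\max(2m+1,m^2)$. Consider the orientation-preserving homeomorphisms of $Z$ that commute with $G$ and preserve the fibre over $x$. The Zariski closure of their image in $\mathrm{Sp}(H^1(Z,\mathbb C))$ contains the commutator subgroup of the centralizer of $G$.

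**(H) $p$-adic Hodge theory.** Let $L/\mathbb Q_p$ be finite. For a de Rham representation $V$ of $G_L$, the space $D_{\rm pst}(V)$ has dimension $\dim V$ over $\mathbb Q_p^{\rm nr}$, and naturally
$$\mathbb D(V):=D_{\rm pst}(V)\otimes_{\mathbb Q_p^{\rm nr}}\bar L=D_{\rm dR}(V)\otimes_L\bar L .$$
Subquotients of de Rham representations are de Rham, and the functors $\mathbb D$ and $\mathrm{Fil}^1\mathbb D$ are exact [Fo, Be]. For the étale cohomology of a smooth proper variety, $D_{\rm dR}$ is functorially the de Rham cohomology with its Hodge filtration.

We also use the following theorem of Betts and Stix [BS, §3], which rests on [Sh]. Let $C\to B$ be a smooth proper morphism of smooth $L$-varieties, and let $b_0\in B(L)$. For all $b\in B(L)$ near $b_0$, Gauss–Manin parallel transport $H^1_{\rm dR}(C_b)\otimes_L\bar L\to H^1_{\rm dR}(C_{b_0})\otimes_L\bar L$ is the scalar extension of an isomorphism
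$$D_{\rm pst}\,H^1_{\text{ét}}(C_{b,\bar L},\mathbb Q_p)\xrightarrow{\ \sim\ }D_{\rm pst}\,H^1_{\text{ét}}(C_{b_0,\bar L},\mathbb Q_p).$$
No good reduction is assumed.

## 3. Theorem B implies the other results

*Proof of Theorem A.* Enlarging $S$ can only enlarge $\mathcal N_v(\mathcal X)$. So we may assume that $S$ contains the places above $p$ and that $\pi$ extends to a smooth proper morphism over $\mathcal X$. Then $\mathbb V$ extends to a lisse sheaf on $\mathcal X$. By Theorem B(1), it gives a representation $\varrho:\Pi\to\mathrm{GL}_N(\mathbb Z_p)$.

For $w\notin S$ and $x_w\in\mathcal X(\mathcal O_w)$, the representation $\varrho\circ s_{x_w}$ is unramified. Its Frobenius trace depends only on the reduction of $x_w$, so it lies in a finite set $\Theta_w\subset\mathbb Z_p$. Take $T$ as in (F).

Let $x\in\mathcal N_v(\mathcal X)$. For $k\ge1$, consider the continuous homomorphisms $\tau:G_F\to\mathrm{GL}_N(\mathbb Z/p^k)$ that are unramified at the finite places outside $S$ and satisfy, modulo $p^k$,
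$$\operatorname{tr}\tau(\mathrm{Frob}_w)\in\Theta_w\quad(w\in T),\qquad \operatorname{tr}\tau|_{G_v}=\operatorname{tr}(\varrho\circ s_x).\tag{1}$$
They form a finite set by Hermite's theorem. The set is nonempty: apply the Definition to $\Delta'=\Delta\cap\ker(\varrho\bmod p^k)$ and take $\tau=\varrho\circ s$. The inverse limit over $k$ is therefore nonempty. It gives a representation $\tau:G_F\to\mathrm{GL}_N(\mathbb Z_p)$, unramified at the same places, that satisfies (1) exactly.

By (F), there are at most $\prod_{w\in T}|\Theta_w|$ possibilities for $\operatorname{tr}\tau$. Hence there are finitely many possibilities for the semisimplification of $\mathbb V_x\otimes\mathbb Q_p$. Theorem B(2) completes the proof. ∎

*Proof of Corollary 1.* Here $p$ is odd. Let $\Delta_n$ be the maximal quotient of $\Delta$ of nilpotency class at most $n$; it is $\Delta_n^{\{p\}}$ in [K]. The base point identifies $H^1(G_F,\Delta_n)$ with the conjugacy classes of sections of $\Delta_n\rtimes G_F\to G_F$. Locally, Kim's class of a point $x_w$ corresponds to $s_{x_w}$.

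Let $x\in X(F_v)_\infty$, and let $\Delta'$ be as in the Definition. The finite $p$-group $\Delta/\Delta'$ is a quotient of some $\Delta_n$. Choose $(x_w)\in X(\mathbb A_F)_{n+1}$ with $x_v=x$. This adelic point lies in the kernel of $rec_n$. By the last proposition of [K, §2], its local classes in $H^1(G_w,\Delta_n)$ come from one global class. That class gives the required section modulo $\Delta'$. Thus $X(F_v)_\infty\subset\mathcal N_v(\mathcal X)$ for a proper model $\mathcal X$. ∎

*Proof of Corollary 2.* For a point $(x_w)$ of the finite descent set, there is a section of $\pi_1(X)\to G_F$ whose restriction to each $G_w$ comes from $x_w$ [HS, Theorem 11]. Hence $x_v\in\mathcal N_v(\mathcal X)$. ∎

The rest of the paper proves Theorem B.

## 4. The family

Write $\bar K=\bar F_v$, and regard $\bar F$ as a subfield of $\bar K$. Fix a field isomorphism $\bar K\cong\mathbb C$, so that varieties over $\bar K$ can be viewed as complex varieties.

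### 4.1 Choices

Choose an odd prime $c\ne p$ such that
$$\Big(\frac pc\Big)=-1,\tag{2}$$
and a power $m$ of $p$ with $m>c$.

There is a connected étale Galois cover of $X_{\bar F}$, of $p$-power degree, whose compactification $X'$ has genus at least $2$. If $X$ has genus at least $2$, take the trivial cover. In genus $0$, take the Fermat cover of exponent $p^2$, branched at three cusps. In genus $1$, take a cover with non-abelian group of order $p^3$; it must ramify at a cusp.

Let $Y\to X'$ be a connected cyclic étale cover of degree $m^3$, and let $\sigma$ be a deck transformation of order $m$. Then $\langle\sigma\rangle$ acts freely, and
$$\Sigma:=Y/\langle\sigma\rangle\quad\text{has genus greater than }m^2=\max(2m+1,m^2).$$
Let $Y^\circ\subset Y$ be the preimage of $X_{\bar F}$. Descend these data to a finite extension $F_1$ of $F$.

A $p$-adic field has only finitely many extensions of bounded degree. So there is a finite extension $K\subset\bar K$ of $F_1F_v$ such that every point of $X(F_v)$ lifts to $Y^\circ(K)$. Let $I$ be the inertia group of $K$. Its image under the cyclotomic character contains $1+q_0\mathbb Z_p$ for some power $q_0>1$ of $p$.

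Write $g_Y$ for the genus of $Y$, and put
$$d=g_Y-1+\frac{c+1}2,\qquad r=4d^2+1 .$$
Finally, choose a power $q$ of $p$, with $p^2\mid q$ and $q>c+1$, so large that there are distinct integers $j_1,\dots,j_r$ satisfying
$$j_\nu\equiv1\pmod{q_0},\qquad \frac{c-1}{2c}<\frac{j_\nu}q<\frac12 .\tag{3}$$
This is possible because $d$ and $r$ do not depend on $q$.

### 4.2 Construction

Work first over $\bar F$. Let $\beta:B\to Y$ be the maximal abelian étale cover of exponent $q$. For $0\le i\le c$, let $\Gamma_i\subset B\times Y$ be the graph of $\sigma^i\circ\beta$. These graphs are disjoint. Put
$$D=\sum_{i=0}^ck_i\Gamma_i,\qquad (k_0,k_1,\dots,k_c)=(-c,1,\dots,1).$$

The class of $D$ in $H^2(B\times Y,\mu_q)$ vanishes. Indeed, $D$ is pulled back from $Y\times Y$ by $\beta\times\mathrm{id}$. The Künneth component in $H^0\otimes H^2$ is zero because $\sum k_i=0$. The other two components are killed, because $\beta^*$ is zero on $H^1(Y,\mathbb Z/q)$ and on $H^2(Y,\mathbb Z/q)$.

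By the Kummer sequence, there are a rational function $f$ and a divisor $D'$ with $\operatorname{div}f=D+qD'$. Let $C$ be the normalization of $B\times Y$ in the extension $z^q=f$. Fix a primitive $q$-th root of unity $\zeta$, and let $t$ be the deck transformation with $t^*z=\zeta z$. It acts on cohomology by pullback.

Each $k_i$ is prime to $q$. So, étale locally along $\Gamma_i$, the cover extracts a $q$-th root of a local equation of $\Gamma_i$. Away from the $\Gamma_i$ it is étale. Hence $C\to B$ is smooth and projective. Each fibre $C_b$ is a connected cyclic cover of $Y$, totally ramified at the $c+1$ points $\sigma^i\beta(b)$ and unramified elsewhere.

Descend these data to a finite extension $F_2$ of $F_1(\zeta)$, and then regard $B$ and $C$ as schemes over $F_1$. Thus $B\to Y$ is finite étale, and $B_{\bar K}=B\otimes_{F_1}\bar K$ is a disjoint union of Galois conjugates of the original curve. Over each component, $C$ has the description above, with the same $Y$, $\sigma$ and $k_i$. The root of unity $\zeta$ is now a locally constant function $b\mapsto\zeta(b)$ on $B_{\bar K}$.

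Let $\mathcal C$ be the preimage of $Y^\circ$ under $C\to B\to Y$. Let $\pi:\mathcal C\to Y^\circ\to X$ be the composite. It is smooth and projective of relative dimension one.

### 4.3 Proof of Theorem B(1)

The kernel of $\mathrm{GL}_N(\mathbb Z_p)\to\mathrm{GL}_N(\mathbb F_p)$ is pro-$p$. So it suffices to show that $R^1\pi_*\mathbb F_p$ is geometrically unipotent, that is, an iterated extension of constant sheaves over $\bar F$.

Unipotence is preserved by subquotients, extensions and Galois conjugation. It is also preserved by direct image along étale Galois covers of $p$-power degree, since a $p$-group acts unipotently in characteristic $p$. It therefore suffices to treat the family $C\to B$ as first constructed over $\bar F$.

Let $a:(B\times Y)\setminus\bigcup\Gamma_i\to B$ be the projection. The Gysin sequence
$$0\to H^1(Y,\mathbb F_p)\to R^1a_*\mathbb F_p\to\mathbb F_p(-1)^{c+1}$$
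has constant outer terms, so $R^1a_*\mathbb F_p$ is unipotent. Let $\mathcal F$ be the direct image of $\mathbb F_p$ from $C$, restricted to the complement of the $\Gamma_i$. It is an iterated extension of copies of $\mathbb F_p$. Hence $R^1a_*\mathcal F$ is unipotent. The local system with fibres $H^1(C_b,\mathbb F_p)$ embeds in it by restriction to the punctured curves. ∎

### 4.4 Hodge bundles

For $0<j<q$ prime to $p$, let $\mathcal H_j$ be the $\zeta^j$-eigenbundle of $t$ in the relative first de Rham cohomology of $C$ over $B_{\bar K}$. It is stable under the Gauss–Manin connection.

**Lemma 1.** *The bundle $\mathcal H_j$ has rank $2d$. On each component of $B_{\bar K}$, the quotient $\mathcal H_j/\mathrm{Fil}^1$ has negative degree and rank*
$$a_j=g_Y-1+\lceil cj/q\rceil .$$
*In particular, $\mathrm{Fil}^1\mathcal H_{j_\nu}$ has rank $d$ for every $\nu$.*

*Proof.* In this proof, $B$ denotes one component. The $\zeta^j$-eigensheaf of the direct image of $\mathcal O_C$ on $B\times Y$ is the line bundle
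$$\mathcal L^{-1}=z^j\,\mathcal O\big(\lfloor\tfrac jq\operatorname{div}f\rfloor\big).$$
So $\mathcal L$ is numerically equivalent to $\sum\alpha_i\Gamma_i$, where $\alpha_i\in(0,1)$ is the fractional part of $jk_i/q$. Its degree on the fibres of $\mathrm{pr}:B\times Y\to B$ is $\sum\alpha_i=\lceil cj/q\rceil>0$. Hence $\mathrm{pr}_*\mathcal L^{-1}=0$, and $\mathcal H_j/\mathrm{Fil}^1=R^1\mathrm{pr}_*\mathcal L^{-1}$ has rank $a_j$.

By Serre duality, $\mathrm{Fil}^1\mathcal H_j$ has rank $a_{q-j}=2d-a_j$. Condition (3) gives $a_{j_\nu}=d$.

Let $\omega$ be the pullback of the canonical class of $Y$. Then $\omega\cdot\Gamma_i=-\Gamma_i^2=2g_B-2$. Grothendieck–Riemann–Roch for $\mathrm{pr}$ gives
$$\deg R^1\mathrm{pr}_*\mathcal L^{-1}=-\tfrac12\,\mathcal L\cdot(\mathcal L+\omega)=-(g_B-1)\sum_i\alpha_i(1-\alpha_i)<0.\qquad∎$$

## 5. The hermitian form is not split at $p$

Let $\phi_q$ be the $q$-th cyclotomic polynomial. Put $E_0=\mathbb Q[t]/(\phi_q)$ and $E=E_0\otimes\mathbb Q_p$. The latter is a totally ramified field extension of $\mathbb Q_p$. For $b\in B(\bar K)$, let
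$$V_b=\ker\phi_q(t)\subset H^1_{\text{ét}}(C_{b},\mathbb Q_p),$$
where $C_b$ is the fibre over $\bar K$. By Lemma 1, $\dim_EV_b=2d$.

**Proposition 2.** *The cup product is nondegenerate on $V_b$, and every totally isotropic $E$-subspace of $V_b$ has dimension less than $d$.*

*Proof.* We have $V_b=H\otimes\mathbb Q_p$, where $H=\ker\phi_q(t)\subset H^1(C_b(\mathbb C),\mathbb Q)$. The ring $\mathbb Z[1/p][t]/(t^q-1)$ is a product of cyclotomic rings, and its idempotents are fixed by $t\mapsto t^{-1}$. Hence the lattice $H\cap H^1(C_b(\mathbb C),\mathbb Z[1/p])$ is an orthogonal direct summand, and the cup product is perfect on it.

There is a unique $E_0$-valued hermitian form $h$ on $H$ with
$$\langle u,u'\rangle=\operatorname{Tr}_{E_0/\mathbb Q}\big((t-t^{-1})\,h(u,u')\big).$$
An $E$-subspace of $V_b$ is totally isotropic for the cup product exactly when it is so for $h$. Let $E_0^+$ be the real subfield of $E_0$, and put $\epsilon=(-1)^d\det h\in (E_0^+)^\times$, which is well defined modulo norms from $E_0$.

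Suppose that $V_b$ has a totally isotropic subspace of dimension $d$. In an adapted basis the Gram matrix has a zero $d\times d$ diagonal block. So $\epsilon$ is a local norm at the unique place of $E_0^+$ above $p$. We show that this contradicts Hilbert reciprocity.

At a finite place not above $p$, the extension $E_0/\mathbb Q$ is unramified and $t-t^{-1}$ is a unit. So $h$ is unimodular on our lattice, and $\epsilon$ is a unit up to norms. Hence it is a local norm.

The real places correspond to the pairs of embeddings $t\mapsto\zeta(b)^{\pm j}$, with $0<j<q/2$ and $p\nmid j$. By Riemann's bilinear relations, $h$ has signature $(a_j,2d-a_j)$ at such a place, up to order. So $\epsilon$ has sign $(-1)^{d-a_j}$ there. It remains to show that $\sum_j(d-a_j)$ is odd.

The number $d-a_j=\frac{c-1}2-\lfloor cj/q\rfloor$ counts the integers $i$ with $cj/q<i\le\frac{c-1}2$. Counting the pairs $(i,j)$ in the other order gives
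$$\sum_j(d-a_j)=\lambda(q)-\lambda(q/p),\qquad \lambda(a):=\sum_{i=1}^{(c-1)/2}\Big\lfloor\frac{ia}c\Big\rfloor .$$
For $c\nmid a$, Gauss's lemma gives
$$\Big(\frac ac\Big)=(-1)^{\lambda(a)+(a-1)(c^2-1)/8}.$$
Since $p^2\mid q$, the integers $q$ and $q/p$ have the same parity. Therefore, by (2),
$$(-1)^{\lambda(q)-\lambda(q/p)}=\Big(\frac qc\Big)\Big(\frac{q/p}c\Big)=\Big(\frac pc\Big)=-1.\qquad∎$$

**Lemma 3.** *Let $L/K$ be finite and $b\in B(L)$. There are $E[G_L]$-submodules $W\subset W^\perp\subset V_b$, of $E$-dimensions $d-e$ and $d+e$ with $e\ge1$, such that $W^\perp/W$ is a semisimple $E[G_L]$-module.*

*Proof.* The group $G_L$ commutes with $t$ and preserves the cup product up to scalars in $\mathbb Q_p^\times$. Let $W$ be a maximal totally isotropic $E[G_L]$-submodule. By Proposition 2, $\dim_EW=d-e$ with $e\ge1$.

The pairing on $M=W^\perp/W$ is nondegenerate. For a submodule $M'\subset M$, the submodule $M'\cap M'^\perp$ is totally isotropic, so it is zero by maximality of $W$. Thus $M=M'\oplus M'^\perp$. ∎

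## 6. Monodromy

Let $b_1,\dots,b_r\in B(\bar K)$ lie over one point $y_0\in Y(\bar K)$. Let $H_\nu$ be the fibre of $\mathcal H_{j_\nu}$ at $b_\nu$. Let $B'$ be the connected component containing $b'=(b_1,\dots,b_r)$ of the $r$-fold fibre product of $B_{\bar K}$ over $Y_{\bar K}$. In this section we work over $\mathbb C$.

**Proposition 4.** *The monodromy of $\pi_1(B',b')$ is Zariski dense in $\prod_\nu\mathrm{PGL}(H_\nu)$.*

Point-pushing monodromy is also studied in [LLS]. We deduce the statement we need from (M).

*Proof.* **Step 1: a Galois cover of $\Sigma$.** Let $x\in\Sigma$ be the image of $y_0$. Let $Z\to\Sigma$ be the Galois closure of a compositum of the covers $C_{b_\nu}\to Y$, and let $G$ be its group. It is unramified outside $x$.

The cover $Z\to Y$ is a compositum of cyclic covers. So $A=\mathrm{Gal}(Z/Y)$ is an abelian normal subgroup of index $m$ in $G$. Hence the irreducible representations of $G$ have dimension at most $m$, and (M) applies.

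Let $\chi_\nu$ be the character by which $A$ acts on the function $z^{j_\nu}$ of $C_{b_\nu}$. (Here we may change $f$ by a $q$-th power so that it restricts to a nonzero rational function on this fibre.) Pullback identifies $H_\nu$ with the $\chi_\nu$-eigenspace of $H^1(Z,\mathbb C)$. On the canonical inertia generators at $y_0,\sigma y_0,\dots,\sigma^{m-1}y_0$, the character $\chi_\nu$ takes the values
$$(\eta_\nu^{-c},\underbrace{\eta_\nu,\dots,\eta_\nu}_{c},1,\dots,1),\qquad\eta_\nu=\exp(2\pi\sqrt{-1}\,j_\nu/q).$$
Conjugation by $G/A$ shifts this vector cyclically.

From any shift we can recover $\eta_\nu$, as the only repeated entry other than $1$. We can also recover the shift, because $\eta_\nu^{-c}\notin\{1,\eta_\nu\}$. By (3), the $2r$ numbers $\eta_\nu^{\pm1}$ are distinct. So the $2mr$ conjugates of the characters $\chi_\nu^{\pm1}$ are distinct.

It follows that the representations $\mathrm{Ind}_A^G\chi_\nu$ and their duals are $2r$ pairwise non-isomorphic irreducible representations. The multiplicity space of $\mathrm{Ind}_A^G\chi_\nu$ in $H^1(Z,\mathbb C)$ is $H_\nu$. Therefore the centralizer of $G$ in $\mathrm{Sp}(H^1(Z,\mathbb C))$ has $\prod_\nu\mathrm{GL}(H_\nu)$ as a direct factor.

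**Step 2: the mapping class group.** Let $\Lambda\subset\mathrm{Mod}(\Sigma,x)$ be the subgroup of classes that have a lift to $Y$ which fixes every point above $x$ and lifts further, commuting with $t$, to every $C_{b_\nu}$. The lift to $Y$ is unique. The lift to $C_{b_\nu}$ is unique up to a power of $t$, and $t$ is a scalar on $H_\nu$. So $\Lambda$ acts projectively on each $H_\nu$.

The homeomorphisms of $Z$ in (M) descend to $\Sigma$, $Y$ and every $C_{b_\nu}$. A finite-index subgroup of them fixes the points of $Y$ above $x$, and so gives elements of $\Lambda$. By (M) and Step 1, the image of $\Lambda$ is Zariski dense in the connected group $\prod_\nu\mathrm{PGL}(H_\nu)$.

**Step 3: point pushing.** By the Birman exact sequence, $\pi_1(\Sigma,x)$ is a normal subgroup of $\mathrm{Mod}(\Sigma,x)$. The Zariski closure of the image of $\Lambda\cap\pi_1(\Sigma,x)$ is therefore normal in $\prod_\nu\mathrm{PGL}(H_\nu)$. So it is a product of some of the factors, and in particular it is connected.

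Take a loop in $B'$, and an isotopy of $\Sigma$ that pushes $x$ along the image of this loop. The isotopy lifts to $Y$, carrying the branch points with it. It then lifts to a $t$-equivariant trivialization of each of the $r$ families of curves along the loop. Thus $\pi_1(B',b')$ lies in $\Lambda\cap\pi_1(\Sigma,x)$ and acts by its projectivized monodromy. It has finite index there, so its image has the same Zariski closure.

Suppose that the factor $\mathrm{PGL}(H_\nu)$ is missing from this closure. Then the pullback of $\mathcal H_{j_\nu}$ to $B'$ by the $\nu$-th projection has scalar monodromy. It is therefore a direct sum of copies of a line bundle of degree zero. Such a bundle has no quotient of negative degree, which contradicts Lemma 1. ∎

## 7. Proof of Theorem B(2)

Suppose that infinitely many $x\in X(F_v)$ give the same semisimplification of $\mathbb V_x\otimes\mathbb Q_p$. Lift them to an infinite set $\Omega\subset Y^\circ(K)$. Since $Y(K)$ is compact, $\Omega$ accumulates at some $y_0\in Y(K)$.

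Choose a finite extension $L\subset\bar K$ of $K$ and a point $b_0\in B(L)$ above $y_0$. Let $U$ be a small closed disc over $K$ around $y_0$, whose coordinate is a rational function on $Y_K$. Over $U_L$, the étale map $B\to Y$ has a unique analytic section through $b_0$. For $y\in U(K)$, it gives a point $b(y)\in B(L)$. Write $V_y=V_{b(y)}$, an $E[G_L]$-module. We may shrink $U$ freely and assume that $\Omega\subset U(K)$.

### 7.1 A constant middle subquotient

If $y\in\Omega$ lies above $x$, then the $L$-curve $C_{b(y)}$ is a component of $\pi^{-1}(x)\otimes_{F_v}L$. So $V_y$ is an $E[G_L]$-quotient of $E\otimes_{\mathbb Z_p}\mathbb V_x$. The semisimplification of this last module does not depend on $y\in\Omega$.

Choose $W_y\subset W_y^\perp\subset V_y$ by Lemma 3. The modules $W_y^\perp/W_y$ are semisimple, so they are all isomorphic to summands of one fixed semisimple module. After passing to an infinite subset of $\Omega$, there is a single $E[G_L]$-module $M$ with
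$$W_y^\perp/W_y\cong M\quad\text{for all }y\in\Omega,\qquad\dim_EM=2e>0.\tag{4}$$

### 7.2 Conjugate Hodge filtrations

Put $\xi=\zeta(b_0)$. By (3), there are elements $g_1,\dots,g_r\in I$ with
$$g_\nu(\xi)^{j_\nu}=\xi .\tag{5}$$
They fix $\mathbb Q_p^{\rm nr}$ and $K$, but need not fix $L$.

Let $V$ be an $E$-linear de Rham representation of $G_L$. The operator $1\otimes g_\nu$ on $\mathbb D(V)=D_{\rm pst}(V)\otimes_{\mathbb Q_p^{\rm nr}}\bar K$ is a semilinear bijection. It is natural in $V$ and commutes with $t$. Define $\bar K$-vector spaces
$$\mathbb D_\xi(V)=\ker\big(t-\xi\mid\mathbb D(V)\big),\qquad P_\nu(V)=\mathbb D_\xi(V)\cap(1\otimes g_\nu)\,\mathrm{Fil}^1\mathbb D(V).$$
Since $t$ has finite order, (H) shows that $\mathbb D_\xi$ and all the $P_\nu$ are exact functors. Since $E\otimes_{\mathbb Q_p}\mathbb Q_p^{\rm nr}$ is a field, $\dim_{\bar K}\mathbb D_\xi(V)=\dim_EV$.

For $y\in U(K)$, let $T_y:\mathbb D(V_y)\to\mathbb D(V_{y_0})$ be parallel transport. It commutes with $t$, because $t$ is horizontal. By the theorem of Betts and Stix in (H), it also commutes with each $1\otimes g_\nu$ once $U$ is small enough. Put
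$$H_0=\mathbb D_\xi(V_{y_0}),\qquad \Phi_\nu(y)=T_y\,P_\nu(V_y)\subset H_0 .$$
The space $H_0$ has dimension $2d$.

**Lemma 5.** *Each $\Phi_\nu(y)$ has dimension $d$. Under the map*
$$\Phi=(\Phi_1,\dots,\Phi_r):U(K)\to\mathrm{Gr}(d,H_0)^r,$$
*the preimage of every proper Zariski closed subset is finite.*

*Proof.* We first identify $\Phi$ with a period map. Put $b_\nu(y)=g_\nu(b(y))\in B(\bar K)$ and $b_\nu=g_\nu(b_0)$. Since $g_\nu$ fixes $K$, the map $y\mapsto b_\nu(y)$ is the local section of $B\to Y$ through $b_\nu$. Define $H_\nu$ and $B'$ from these points as in §6.

Base change along $g_\nu$ gives $g_\nu$-semilinear bijections
$$\theta_\nu:H^1_{\rm dR}(C_{b(y)}/\bar K)\to H^1_{\rm dR}(C_{b_\nu(y)}/\bar K).$$
They respect $t$ and the Hodge filtration. They also respect parallel transport. Indeed, transport is given by convergent power series in the coordinate of $y$, and $g_\nu$ is continuous and fixes that coordinate.

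At $y_0$, the composite $\theta_\nu\circ(1\otimes g_\nu)^{-1}$ is $\bar K$-linear and commutes with $t$. By (5), $\zeta(b_\nu)^{j_\nu}=\xi$, so this composite identifies $H_0$ with $H_\nu$. Moreover,
$$\Phi_\nu(y)=H_0\cap(1\otimes g_\nu)\,T_y\mathrm{Fil}^1\mathbb D(V_y).$$
Hence the identification carries $\Phi_\nu(y)$ to the parallel transport to $b_\nu$ of the fibre of $\mathrm{Fil}^1\mathcal H_{j_\nu}$ at $b_\nu(y)$. This space has dimension $d$ by Lemma 1.

Up to fixed linear isomorphisms, $\Phi$ is thus the $p$-adic period map of $B'$ at $b'$, with values in $\prod_\nu\mathrm{Gr}(d,H_\nu)$. Its Plücker coordinates are power series over a finite extension of $K$, and we take $U$ small enough that they converge on it.

We now compare with the complex period map, as in [LV, §3]. These series are obtained by formally solving the algebraic Gauss–Manin connection. Under $\bar K\cong\mathbb C$, they are therefore also the Taylor series of the complex period map on the universal cover of $B'$. The image of the complex period map is stable under monodromy. By Proposition 4, its Zariski closure is stable under $\prod_\nu\mathrm{PGL}(H_\nu)$, so it is the whole product of Grassmannians.

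Let $Q$ be a multihomogeneous polynomial that does not vanish identically on this product. By analytic continuation over $\mathbb C$, the power series $Q\circ\Phi$ is nonzero. By Strassmann's theorem it has finitely many zeros in $U(K)$. ∎

### 7.3 A dimension count

Let $\mathcal T$ be the variety of pairs $(J,u)$, where $J\subset H_0$ is a subspace of dimension $d+e$ and $u:J\to\mathbb D_\xi(M)$ is a linear surjection. The group $\mathrm{GL}(H_0)$ acts transitively on $\mathcal T$, so $\dim\mathcal T\le4d^2$. Consider the constructible set
$$\mathcal I=\big\{(J,u,R_1,\dots,R_r)\in\mathcal T\times\mathrm{Gr}(d,H_0)^r:\ u(R_\nu\cap J)=P_\nu(M)\text{ for all }\nu\big\}.$$

For $y\in\Omega$, take $J=T_y\mathbb D_\xi(W_y^\perp)$, and let $u$ be induced by (4). Exactness of $\mathbb D_\xi$ and $P_\nu$ gives
$$\Phi_\nu(y)\cap J=T_yP_\nu(W_y^\perp),\qquad u(\Phi_\nu(y)\cap J)=P_\nu(M).$$
So $\Phi(\Omega)$ lies in the projection of $\mathcal I$ to $\mathrm{Gr}(d,H_0)^r$.

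Now fix any $(J,u)\in\mathcal T$. The kernel of $u$ has dimension $d-e$. The subspaces $R\in\mathrm{Gr}(d,H_0)$ with $R+J=H_0$ and $R\cap\ker u=0$ form a dense open set. On this set,
$$R\longmapsto u(R\cap J)$$
is a morphism to $\mathrm{Gr}(e,\mathbb D_\xi(M))$. It is surjective, because the stabilizer of the flag $\ker u\subset J$ surjects onto $\mathrm{GL}(\mathbb D_\xi(M))$. Its target has dimension $e^2$, which is positive by Lemma 3.

Hence each condition $u(R_\nu\cap J)=P_\nu(M)$ confines $R_\nu$ to a set of dimension at most $d^2-1$. Since $r=4d^2+1$,
$$\dim\mathcal I\le4d^2+r(d^2-1)<rd^2=\dim\mathrm{Gr}(d,H_0)^r .$$
So $\Phi(\Omega)$ lies in a proper Zariski closed subset. By Lemma 5, $\Omega$ is finite, a contradiction. This proves Theorem B, and with it Theorem A and both corollaries. ∎
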